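\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,enumerate}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\bD}{\mathbf D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sU}{\mathsf U}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\OO}{\mathscr O}
\newcommand{\op}{\mathrm{op}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
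\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The Neumann magnetic Laplacian from BCS theory]
{Surface superconductivity and the 3D Neumann magnetic Laplacian from BCS theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Neumann magnetic Laplacian from the microscopic theory of
superconductivity. We consider the Bardeen--Cooper--Schrieffer (BCS) functional for
fermions in a magnetic field, confined by a hard wall to a smooth bounded domain of
$\R^3$. At weak coupling, and for a sample large compared with the coherence length, we
prove that the shift of the critical temperature is given by the lowest magnetic Neumann
eigenvalue. The free energy and the pair wave function are given by the Ginzburg--Landau
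functional with no boundary term. In particular, the Saint-James--de Gennes value of the
third critical field and the nucleation along the apparent contour hold in BCS theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a bounded connected open subset of $\R^3$ with smooth boundary, and let
$\bA\in C^\infty(\overline\Omega,\R^3)$. We set $\bD=-i\nabla-\bA$ and
\[
\lambda(\bA)=\min\Big\{\int_\Omega|\bD\psi|^2\,\dd x\ :\ \psi\in H^1(\Omega),\ \|\psi\|=1\Big\}.
\]
This is the lowest eigenvalue of $\bD^2$ with the Neumann condition
$\mathbf n\cdot\bD\psi=0$ on $\partial\Omega$.

This eigenvalue owes its importance to Saint-James and de Gennes \cite{SJdG}, who
predicted that it decides when a sample in a magnetic field becomes superconducting.
Their argument starts from the Ginzburg--Landau theory and depends entirely on the
boundary condition: the Dirichlet condition would produce no surface effect. Yet the
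Dirichlet condition is the one that electrons satisfy at a hard wall. Our purpose is to
prove the prediction, boundary condition included, from the microscopic theory
\cite{BCS}.

\subsection{On the results of Helffer--Morame and H\'erau--Raymond}

When the field is constant and strong, $\lambda$ is known with great accuracy. Let
$\nabla\times\bA_0=\mathbf e_3$, let $\Theta_0\simeq0.59$ be the de Gennes constant, and
let $\Gamma=\{x\in\partial\Omega:\mathbf n(x)\cdot\mathbf e_3=0\}$ be the apparent
contour. We call $\Omega$ \emph{generic} if $\Gamma$ is a smooth closed curve on which
$\mathbf n\cdot\mathbf e_3$ vanishes to first order, and if the curvature function
denoted by $K$ in \cite{HR} has a unique minimum on $\Gamma$, which is non-degenerate.

\begin{theorem}[\cite{LP,HM02,HM04,HR}]\label{thm.known}
As $B\to+\infty$, we have $\lambda(B\bA_0)=\Theta_0B+o(B)$. If $\Omega$ is generic, there
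are $\gamma_1>0$ and $\gamma_2,\gamma_3\in\R$ such that
\begin{equation}\label{eq.HR}
\lambda(B\bA_0)=\Theta_0B+\gamma_1B^{\frac23}+\gamma_2B^{\frac12}+\gamma_3B^{\frac13}
+o(B^{\frac13}).
\end{equation}
In this case the eigenvalue is simple for large $B$, and the ground state is localized
within a distance of order $B^{-\frac13}$ of $\Gamma$.
\end{theorem}

The second term is due to Helffer and Morame. The last two terms, the simplicity and the
scale of localization are due to H\'erau and Raymond. Fournais and Helffer
\cite{FH09,FH10} proved that $\lambda$ determines the third critical field of the
Ginzburg--Landau functional. All these works take the Neumann condition as given.

\subsection{On the BCS model}

We use the BCS functional in the form studied in \cite{HHSS,FHSS12}. The small parameter
$\hbar$ measures the Fermi wavelength. The one-body Hamiltonian is
\[
P=\hbar^2\big(-i\nabla-\tfrac12\bA\big)^2-1,\qquad
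\mathrm{Dom}(P)=H^2(\Omega)\cap H^1_0(\Omega).
\]
The factor $\frac12$ is there because an electron carries half the charge of a pair. We
identify operators with their kernels, and a bar denotes complex conjugation. A
\emph{state} is a self-adjoint operator on $L^2(\Omega)\oplus L^2(\Omega)$ of the form
\[
\varrho=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},
\qquad 0\leq\varrho\leq1,\qquad \Tr(P+1)\gamma<+\infty .
\]
The pair wave function $\alpha(x,y)$ is then symmetric, and
$\|\alpha\|_{L^2}^2\leq\Tr\gamma$. At temperature $T>0$ and coupling $g>0$, the free
energy is
\[
\cF(\varrho)=\cF_0(\varrho)-g\iint_{\Omega^2}V\Big(\frac{x-y}\hbar\Big)|\alpha(x,y)|^2
\,\dd x\,\dd y,\qquad \cF_0(\varrho)=\Tr P\gamma+T\Tr\varrho\ln\varrho .
\]
The unique minimizer of $\cF_0$ is the \emph{normal state} $\varrho_0$, for which
$\gamma=(1+e^{P/T})^{-1}$ and $\alpha=0$. We let $F_0=\cF(\varrho_0)$. The sample is
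\emph{superconducting} when $\inf\cF<F_0$.

\begin{assumption}\label{hyp.V}
We have $V=v^2$, where $v\geq0$ is smooth, radial, nonzero, and supported in
$\{|z|\leq R_0\}$. The largest eigenvalue $\mathfrak e$ of the operator $J_0$ on
$L^2(\R^3)$ with kernel $\frac1{4\pi}v(z)j(z-z')v(z')$, where $j(z)=\sin|z|/|z|$, is
simple.
\end{assumption}

This is the usual $s$-wave assumption. By the Perron--Frobenius theorem on the unit
sphere, it holds if $\hat V>0$ on $\{|k|\leq2\}$, and thus whenever $R_0\leq\frac\pi2$.
The eigenfunction is radial, hence proportional to $vj$, and we normalize it by
\begin{equation}\label{eq.phi0}
\varphi_0=\Big(\int_{\R^3}Vj^2\Big)^{-1}vj,\qquad\text{so that}\qquad
\mathfrak e\|\varphi_0\|^2=\frac1{4\pi}.
\end{equation}
Without field or boundary, the critical temperature $T_c$ is given by (see \cite{HHSS})
\[
g\,b(T_c)=1,\qquad b(T)=\|v\,\mathfrak m_T(-\nabla^2-1)\,v\|_{\op},\qquad
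\mathfrak m_T(E)=\frac{\tanh(E/2T)}E .
\]

The passage from BCS to Ginzburg--Landau goes back to Gor'kov \cite{Go}, and de Gennes
\cite{dG} gave a formal argument for the boundary condition. The first proof is due to
Frank, Hainzl, Seiringer and Solovej \cite{FHSS12,FHSS16}. Fields with nonzero flux were
included by Frank, Hainzl and Langmann \cite{FHL} and by Deuchert, Hainzl and Maier
\cite{DHM1,DHM2}. These results concern systems without boundary, so a constant field
enters through the Landau level $B$ and not through $\Theta_0B$.

The results with a boundary are of a different kind. For tightly bound pairs, Frank, Lemm
and Simon \cite{FLS} obtain a Gross--Pitaevskii functional with the \emph{Dirichlet}
condition. Hainzl, Roos and Seiringer \cite{HRS} and Roos and Seiringer \cite{RS} study
the linearized model on a half-space without field. They show that a wall can raise the
critical temperature at fixed $g$, by a relative amount that tends to $0$ with $g$. To our
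knowledge, the Neumann condition has not been derived rigorously before, with or without a
field.

\subsection{Main results: the Neumann condition from a hard wall}

The coherence length is of order $\eps=\hbar/T_c$. We work in the situation of a
conventional superconductor, where $\hbar\ll\eps\ll1$.

\begin{definition}
A statement holds \emph{in the weak coupling regime} if there are $\eps_0>0$ and a
function $\hbar_0>0$ on $(0,\eps_0)$ such that it holds whenever $\eps<\eps_0$,
$\hbar<\hbar_0(\eps)$ and $g=1/b(\hbar/\eps)$. For $\Lambda\in\R$, we let
\[
T_\Lambda=T_c(1-\varkappa\eps^2\Lambda),\qquad\varkappa=\frac{7\zeta(3)}{12\pi^2}.
\]
\end{definition}

With a state we associate the kernel
$\phi_\varrho(x,y)=2g\,v\big(\frac{x-y}\hbar\big)\alpha(x,y)$. The \emph{profile} of a
kernel $\phi$ is the function $\phi^\sharp\in L^2(\Omega\times\R^3)$ given by
\[
\phi^\sharp(y,z)=\hbar^3\phi(y+\hbar z,y),
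\]
with the value $0$ if $y+\hbar z\notin\Omega$. In the next two theorems, $\Omega$ and
$\bA$ are arbitrary and Assumption \ref{hyp.V} is in force.

\begin{theorem}\label{thm.Tc}
Let $\delta>0$ and $\lambda=\lambda(\bA)$. There is $\eta>0$ such that the following holds
in the weak coupling regime.
\begin{enumerate}[\rm(i)]
\item If $T\geq T_{\lambda-\delta}$, the normal state is the unique minimizer of $\cF$.
\item If $0<T\leq T_{\lambda+\delta}$, the sample is superconducting.
\item If $T\geq T_{\lambda+\eta}$, $\varrho\neq\varrho_0$ and $\cF(\varrho)\leq F_0$, then
$\phi_\varrho\neq0$ and
\[
\|\phi_\varrho^\sharp-\psi\otimes\varphi_0\|\leq\delta\|\phi_\varrho^\sharp\|
\]
for some ground state $\psi$ of the Neumann magnetic Laplacian.
\end{enumerate}
\end{theorem}

Below the transition, we obtain the Ginzburg--Landau functional on the whole of
$H^1(\Omega)$,
\[
\cE_\Lambda(\psi)=\int_\Omega\Big(|\bD\psi|^2-\Lambda|\psi|^2+\frac34|\psi|^4\Big)\dd x .
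\]

\begin{theorem}\label{thm.GL}
Let $\Lambda\in\R$, $\delta>0$ and $T=T_\Lambda$. In the weak coupling regime,
\[
\Big|\frac{8\pi^2\hbar}{\varkappa\eps^2}\big(\inf\cF-F_0\big)
-\min_{H^1(\Omega)}\cE_\Lambda\Big|\leq\delta .
\]
If $\Lambda>\lambda(\bA)$, there is also $\eta>0$ such that, in this regime, every state
with $\cF(\varrho)\leq\inf\cF+\eta\eps^2\hbar^{-1}$ satisfies
$\|\hbar^{-1}\phi_\varrho^\sharp-\psi\otimes\varphi_0\|\leq\delta$ for some minimizer
$\psi$ of $\cE_\Lambda$.
\end{theorem}

Theorems \ref{thm.known} and \ref{thm.Tc} immediately give the following.

\begin{corollary}\label{cor}
Let $\bA=B\bA_0$.
\begin{enumerate}[\rm(i)]
\item Fix $\beta>0$ with $\beta\neq\Theta_0^{-1}$, then $\Lambda$ large enough, and take
$B=\beta\Lambda$. In the weak coupling regime, the sample is superconducting at
temperature $T_\Lambda$ if and only if $\beta<\Theta_0^{-1}$.
\item Let $T_c(B)$ be the supremum of the temperatures at which the sample is
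superconducting. Then
\[
\lim_{\eps\to0}\limsup_{\hbar\to0}
\Big|\frac{T_c-T_c(B)}{\varkappa\eps^2T_c}-\lambda(B\bA_0)\Big|=0 .
\]
If $\Omega$ is generic, the limiting shift has the expansion \eqref{eq.HR}. For large $B$,
the limiting profile at the onset is then unique up to a constant factor, and it is
localized near $\Gamma$.
\end{enumerate}
\end{corollary}

\begin{remark}
A few comments are in order.
\begin{enumerate}[i)]
\item The Landau level corresponds to the threshold $\beta=1$. Corollary \ref{cor}(i) is
therefore the law $H_{c_3}=\Theta_0^{-1}H_{c_2}\simeq1.69\,H_{c_2}$ of \cite{SJdG}.
\item Theorem \ref{thm.Tc} concerns global minimizers of the nonlinear functional, and not
only the linear stability of the normal state. It covers all temperatures outside a window
of relative size $o(\eps^2)$.
\item Since $\bA$ is arbitrary, the asymptotics known for the ball \cite{FP} and for
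variable fields \cite{AAHR} also describe the BCS critical temperature.
\item In view of \cite{HRS,RS}, we do not expect the limits $\hbar\to0$ and $\eps\to0$ to
be interchangeable. Our proof uses compactness and gives no value for $\hbar_0(\eps)$. As
in \cite{FHSS12,DHM1}, the field induced by the currents is not part of the model.
\end{enumerate}
\end{remark}

\subsection{Organization and strategy}

In Section \ref{sec.2}, we eliminate the state and write the free energy as a series over
the Matsubara frequencies $\omega_n=(2n+1)\pi T$, as is customary since \cite{Go}. The
frequency $\omega$ explores the length $r=\hbar/\omega$. A determinant identity splits each
term into a quadratic part and two non-negative parts, which become the quartic term and
the gradient term.

The quadratic parts add up to a quantity of order $|\ln\hbar|$, which we must know up to
$o(1)$. Without boundary, it is controlled by a one-body operator. Near a wall this fails,
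because the local density of states oscillates and can exceed its bulk value. Section
\ref{sec.3} collects the one-body estimates that remain true. Section \ref{sec.4} is the
core of the paper. Using the equations in \emph{both} variables of the pair, we show that
the frequency $\omega$ hardly couples to kernels living in a layer much thinner than $r$.
After summation over all scales, this gain absorbs the excess density of states.

Section \ref{sec.5} takes the two limits. The logarithmic divergence gives compactness as
$\hbar\to0$, and the gradient term gives compactness as $\eps\to0$. The trial states then
show that no boundary condition has to be imposed on $\psi$, which is the Neumann
condition.

\section{A first reduction to a functional of the gap}\label{sec.2}

\subsection{Elimination of the state}

Let $\cK$ be the space of kernels in $L^2(\Omega^2)$ supported in
$\{|x-y|\leq R_0\hbar\}$, and let $\cK_s$ be the subspace of symmetric ones. The
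Hilbert--Schmidt norm is denoted by $\|\cdot\|_2$, so that
$\|\phi^\sharp\|^2=\hbar^3\|\phi\|_2^2$. For $\phi\in\cK$, we always write
\[
\Delta(x,y)=v\Big(\frac{x-y}\hbar\Big)\phi(x,y)=\sum_{j,k}\Delta_{jk}u_j(x)u_k(y),
\]
where $(u_j)$ is an orthonormal basis with $Pu_j=E_ju_j$. For $\omega>0$, we let
\[
r=\frac\hbar\omega,\qquad G=\Big(1+\frac{P^2}{\omega^2}\Big)^{-\frac12},\qquad
S=\frac P\omega G,\qquad \tr=\frac{\hbar^3}\omega\Tr,\qquad\tn A^2=\tr A^*A .
\]
With $M=(P-i\omega)^{-1}\Delta(\bar P+i\omega)^{-1}\Delta^*$, we define
\[
\sA(\phi)=\tn{G\Delta}^2,\qquad\sB(\phi)=\tn{G^{\frac12}\Delta\bar G^{\frac12}}^2,\qquad
\sW(\phi)=\hbar^3\omega\ln|\det(1+M)| .
\]
An index $n\geq0$ on any of these quantities means that $\omega=\omega_n=(2n+1)\pi T$.
Finally,
\[
\cG(\phi)=g^{-1}\|\phi^\sharp\|^2-\sum_{n\geq0}c_n\sW_n(\phi),\qquad
c_n=\frac{4T}{\omega_n}=\frac4{(2n+1)\pi}.
\]
Unless stated otherwise, constants depend only on $\Omega$, $\bA$ and $v$.

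\begin{proposition}\label{prop.gap}
Every state satisfies $4\hbar^3(\cF(\varrho)-F_0)\geq\cG(\phi_\varrho)$. Moreover,
$4\hbar^3(\inf\cF-F_0)=\inf_{\cK_s}\cG$.
\end{proposition}

\begin{proof}
For $\phi\in\cK_s$, completing a square gives
\[
\cF(\varrho)\leq\frac1{4g}\|\phi\|_2^2+\cF_0(\varrho)-\Re\langle\Delta,\alpha\rangle,
\]
with equality when $\phi=\phi_\varrho$. It is thus enough to show that, for every
symmetric Hilbert--Schmidt kernel $\Delta$,
\begin{equation}\label{eq.gibbs}
\inf_\varrho\big(\cF_0(\varrho)-\Re\langle\Delta,\alpha\rangle\big)
=F_0-T\sum_{n\geq0}\ln|\det(1+M_n)| .
\end{equation}
Assume first that $\Delta_{jk}=0$ unless $j,k\leq N$. Let us compress $\varrho$ to the span
of the $(u_j,0)$ and $(0,\bar u_j)$ with $j\leq N$, and to its orthogonal complement. This
preserves the linear terms and does not increase $\Tr\varrho\ln\varrho$. On the
complement, $\Delta$ plays no role. We may therefore work in finite dimension, and we let
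\[
H_\Delta=\begin{pmatrix}P&\Delta\\ \Delta^*&-\bar P\end{pmatrix}.
\]
By the Gibbs principle, the infimum is attained at the state
$(1+e^{H_{-\Delta}/T})^{-1}$ and equals
$\frac12\Tr P-\frac T2\Tr\ln\big(2\cosh(H_\Delta/2T)\big)$. Then \eqref{eq.gibbs} follows
from
\begin{equation}\label{eq.det}
\cosh\frac E{2T}=\prod_{n\geq0}\Big(1+\frac{E^2}{\omega_n^2}\Big),\qquad
\frac{\det(H_\Delta-i\omega)}{\det(H_0-i\omega)}=\det(1+M).
\end{equation}

The general case follows by continuity in $\Delta$. The left-hand side of
\eqref{eq.gibbs} is concave, and it is locally bounded since
$\|\alpha\|_2^2\leq\Tr\gamma$. On the right-hand side, no determinant vanishes since
$H_\Delta-i\omega$ is injective, and the trace norm of $M_n$ is at most
$\omega_n^{-2}\|\Delta\|_2^2$.
\end{proof}

\subsection{Structure of the determinants}

The Cauchy--Schwarz inequality for the sum over $(j,k)$ gives, for all $\phi\in\cK$,
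\begin{equation}\label{eq.CS}
\sB(\phi)\leq\tn{G\Delta}\,\tn{\Delta\bar G}=\sA(\phi)^{\frac12}\sA(\phi^T)^{\frac12},
\end{equation}
where $\phi^T$ is the transposed kernel.

\begin{lemma}\label{lem.WBA}
For $\phi\in\cK_s$, we have $\sW(\phi)\leq\sB(\phi)\leq\sA(\phi)$. The sum
$\sum_nc_n\sB_n(\phi)$ is a non-increasing function of $T$.
\end{lemma}

\begin{proof}
With $X=\omega^{-1}G^{\frac12}\Delta\bar G^{\frac12}$, we have
$\det(1+M)=\det(1+UXU'X^*)$ for some unitary $U,U'$. Hence
$\ln|\det(1+M)|\leq\|X\|_2^2$, that is, $\sW\leq\sB$. The second inequality is
\eqref{eq.CS}. Next, $\mathfrak m_T(E)=4T\sum_n(E^2+\omega_n^2)^{-1}$ and
$(ab)^{-\frac12}=\frac1\pi\int_0^\pi(a\cos^2\vartheta+b\sin^2\vartheta)^{-1}\dd\vartheta$.
Therefore
\[
\sum_nc_n\sB_n(\phi)=\frac{\hbar^3}\pi\sum_{j,k}|\Delta_{jk}|^2\int_0^\pi
\mathfrak m_T\Big(\sqrt{E_j^2\cos^2\vartheta+E_k^2\sin^2\vartheta}\Big)\dd\vartheta,
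\]
and $\mathfrak m_T$ decreases with $T$.
\end{proof}

The next lemma exhibits the three terms of the Ginzburg--Landau functional before any limit
is taken. For $\phi\in\cK_s$ and an amplitude $\mu>0$, we let
\begin{gather*}
Z=G\Delta,\qquad Y=\mu^2r^2ZZ^*,\qquad K=r^{-1}(S\Delta\bar G-G\Delta\bar S),\\
\tilde K=(1+Y)^{-\frac12}K(1+\bar Y)^{-\frac12},\qquad\Phi(s)=s-\ln(1+s).
\end{gather*}
Note that $K=\hbar^{-1}G(P\Delta-\Delta\bar P)\bar G$.

\begin{lemma}\label{lem.UV}
We have $(\hbar\mu)^{-2}\sW(\hbar\mu\phi)=\sA(\phi)-r^2(\sU+\sV)$, where
\[
\sU=\frac{\tr\Phi(Y)}{\mu^2r^4}\geq0,\qquad
\sV=-\frac{\tr\ln(1-\mu^2r^4\tilde K\tilde K^*)}{2\mu^2r^4}\geq\frac12\tn{\tilde K}^2 .
\]
Moreover,
\begin{equation}\label{eq.K}
\tn K^2\leq32(\sU+\sV).
\end{equation}
\end{lemma}

\begin{proof}
In finite dimension, we have
\[
(H_0^2+\omega^2)^{-\frac12}(H_{\hbar\mu\Delta}^2+\omega^2)(H_0^2+\omega^2)^{-\frac12}
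=\begin{pmatrix}1+Y&\mu r^2K\\ \mu r^2K^*&1+\bar Y\end{pmatrix}>0 .
\]
The determinant of this matrix is $\det(1+Y)^2\det(1-\mu^2r^4\tilde K\tilde K^*)$. With
\eqref{eq.det}, this gives the identity, which extends to all $\phi$ by continuity.

Let $\Pi=\mathbf 1(Y>1)$. This projection selects the largest singular values of $Z$. The
operator $\Delta\bar G=Z^T$ has the same singular values, and $\|S\|_{\op}\leq1$. Ky Fan's
maximum principle thus gives $\tn{\Pi SZ^T}\leq\tn{\Pi Z}$. Since $s\leq4\Phi(s)$ for
$s\geq1$,
\[
\tn{\Pi K}^2\leq4r^{-2}\tn{\Pi Z}^2=\frac{4\tr\Pi Y}{\mu^2r^4}\leq16\,\sU .
\]
As $K^T=-K$, the same bound holds for $K\bar\Pi$. Finally,
$\tn{(1-\Pi)K(1-\bar\Pi)}^2\leq4\tn{\tilde K}^2\leq8\sV$.
\end{proof}

\subsection{The bulk problem}

Let us recall the weak coupling expansion of $b$, compare \cite{HS}. On $L^2(\R^3)$, we
let
\[
J_\omega=\Im\,v(-\nabla^2-1-i\omega)^{-1}v,\qquad
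e_n=\langle\varphi_0,J_{\omega_n}\varphi_0\rangle .
\]
The explicit Green function and the spectral theorem give
\begin{equation}\label{eq.J}
\|J_\omega-J_0\|_{\op}\leq C\omega,\qquad\|J_\omega\|_{\op}\leq C\min(1,\omega^{-1}),
\qquad e_n=\frac1{4\pi}+\OO(\omega_n).
\end{equation}
We can write
\[
v\,\mathfrak m_T(-\nabla^2-1)\,v=\sum_nc_nJ_{\omega_n}
=\Big(\sum_{\omega_n\leq1}c_n\Big)J_0+R_T .
\]
As $T\to0$, the Riemann sum $R_T$ converges in norm, and the coefficient of $J_0$ is
$\frac2\pi\ln\frac1T$ plus a convergent quantity. Since $\mathfrak e$ is simple,
perturbation theory gives, for some $b_0\in\R$,
\[
b(T)\|\varphi_0\|^2=\sum_nc_ne_n+o(1)=\frac1{2\pi^2}\ln\frac1T+b_0+o(1).
\]
Consequently, if $T\to0$ and $\ln(T_c/T)\to\tau$, then
\begin{equation}\label{eq.g}
g^{-1}\|\varphi_0\|^2=\sum_nc_ne_n-\frac\tau{2\pi^2}+o(1).
\end{equation}

\section{One-body estimates up to the boundary}\label{sec.3}

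The results of this section hold for $P$ and for $\bar P$. We let
$t(x)=\mathrm{dist}(x,\partial\Omega)$ and
$\|u\|_{H^1_\hbar}^2=\|u\|^2+\|\hbar\nabla u\|^2$.

\subsection{Reflected coordinates}

Near a point of $\partial\Omega$, we use the normal coordinates $(x',t)$. The inverse
metric $a=(a^{ij})$ is block diagonal and $a^{33}=1$. We extend $a$ evenly to $t<0$, which
gives a Lipschitz matrix. We extend $u\in\mathrm{Dom}(P)$ and $Pu$ oddly. The extension of
$u$ is locally in $H^2$ and, with summation over repeated indices,
\begin{equation}\label{eq.chart}
|(\hbar^2a^{ij}\partial_i\partial_j+1)u|\leq|Pu|+C\hbar(|u|+|\hbar\nabla u|).
\end{equation}
The same bound holds with $\partial_ia^{ij}\partial_j$. By a \emph{chart}, we mean either
such a reflected neighborhood or $\Omega$ itself with its Euclidean coordinates.

\subsection{Non-concentration}

The following estimate is of Agmon--H\"ormander type \cite{AH}. We prove it with a Morawetz
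multiplier, in the spirit of \cite{PV}.

\begin{proposition}\label{prop.NC}
For $\hbar\leq\omega\leq1$, $R\geq1$, $y\in\overline\Omega$ and $u\in\mathrm{Dom}(P)$,
\[
\sum_{|\nu|\leq2}\int_{\Omega\cap B(y,R\hbar)}|(\hbar\partial)^\nu u|^2\,\dd x
\leq CR\big(\omega\|u\|^2+\omega^{-1}\|Pu\|^2\big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal N=\omega\|u\|^2+\omega^{-1}\|Pu\|^2$. Then $\|Pu\|^2\leq\omega\mathcal N$ and
$\|u\|_{H^1_\hbar}^2\leq C\mathcal N/\omega$. By local elliptic regularity at the scale
$\hbar$, it is enough to treat $|\nu|\leq1$. We may assume that $R\hbar$ is small, since
otherwise $\omega^{-1}\leq CR$.

We pass to a chart, cut $u$ off at a fixed distance from $y$, and make an affine change of
variables so that $y=0$ and $a(0)=\mathrm{Id}$. After a unitary dilation by $\hbar^{-1}$,
we have a compactly supported $u\in H^2(\R^3)$ such that
\[
f:=-\partial_ia^{ij}\partial_ju-u,\qquad\|f\|^2\leq C\omega\mathcal N,\qquad
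\|u\|_{H^1}^2\leq C\mathcal N/\omega,
\]
with $|\nabla a|\leq C\hbar$ and $|a-\mathrm{Id}|\leq C\hbar|x|$. Let
$\chi=(R^2+|x|^2)^{\frac12}$. An integration by parts gives
\begin{multline*}
\Re\big\langle f,\nabla\chi\cdot\nabla u+\tfrac12(\nabla^2\chi)u\big\rangle
=\Re\int a^{ij}(\partial_i\partial_k\chi)\,\partial_j\bar u\,\partial_ku\\
-\frac12\int(\nabla\chi\cdot\nabla a^{ij})\partial_i\bar u\,\partial_ju
+\frac14\int a^{ij}\partial_i(\nabla^2\chi)\,\partial_j|u|^2,
\end{multline*}
where $\nabla^2$ is the Laplacian. The left-hand side is $\OO(\mathcal N)$. Since
$|\partial^\nu\chi|\leq C\chi^{1-|\nu|}$, replacing $a$ by $\mathrm{Id}$ on the right costs
$\OO(\hbar\|u\|_{H^1}^2)=\OO(\mathcal N)$. Now $\mathrm{Hess}\,\chi\geq w:=R^2\chi^{-3}$ and
$\nabla^2\nabla^2\chi=-15R^4\chi^{-7}\leq0$. Therefore
$\int w|\nabla u|^2\leq C\mathcal N$.

Next we test the equation against $wu$. As $w\leq1$ and $|\nabla w|\leq3w$, we get
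$\int w|u|^2\leq C\int w(|\nabla u|^2+|u||\nabla u|)+C\mathcal N$, and so
$\int w|u|^2\leq C\mathcal N$. We conclude by noting that $w\geq c/R$ for $|x|\leq CR$.
\end{proof}

If $u=Gf$, then $\mathcal N=\omega\|f\|^2$. Applying the adjoint estimate for each fixed
$y$, and using $G\leq1$, we get
\begin{equation}\label{eq.Abound}
\tn{GX}^2+\tn{X\bar G}^2\leq C\min(1,\omega^{-1})\|X^\sharp\|^2,
\qquad X\in\cK,\quad\omega\geq\hbar .
\end{equation}
For $\hbar\leq\omega\leq1$, elliptic regularity up to the boundary and the Sobolev
embeddings on $\Omega\cap B(y,\hbar)$ also give
\begin{equation}\label{eq.point}
|Gf(y)|^2+|\hbar\nabla G^2f(y)|^2\leq C\omega\hbar^{-3}\|f\|^2 .
\end{equation}
Viewing functions $\psi$ and vector fields $F$ as multiplication operators, we deduce that
\begin{equation}\label{eq.mult}
\tn{\psi G}\leq C\|\psi\|_{L^2},\qquad\tn{F\cdot\hbar\nabla G^2}\leq C\|F\|_{L^2}.
\end{equation}

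\subsection{Comparison with the bulk}

\begin{lemma}\label{lem.bulk}
For $\omega\geq\hbar$ and $\phi\in\cK$, with $J_\omega$ acting in the variable $z$,
\[
\big|\sA(\phi)-\langle\phi^\sharp,J_\omega\phi^\sharp\rangle\big|
\leq C\iint\min\Big(1,\frac1\omega,\frac r{t(y)}\Big)|\phi^\sharp|^2\,\dd y\,\dd z .
\]
\end{lemma}

\begin{proof}
Let $v_y=v((\cdot-y)/\hbar)$ and $P_0=-\hbar^2\nabla^2-1$ on $\R^3$. Since
$\omega^{-1}G^2=\Im(P-i\omega)^{-1}$, we have to compare, for each $y$, the imaginary parts
of $v_y(P-i\omega)^{-1}v_y$ and $v_y(P_0-i\omega)^{-1}v_y$. Both are bounded by
$C\min(1,\omega^{-1})$. This settles the case $t(y)\leq2R_0\hbar$.

Otherwise, take a cutoff $\chi$ supported in $B(y,t(y))$ and equal to $1$ on
$B(y,t(y)/2)$. The difference of the two operators is
\[
-v_y(P-i\omega)^{-1}(P\chi-\chi P_0)(P_0-i\omega)^{-1}v_y .
\]
The factor $v_y(P-i\omega)^{-1}$ is $\OO(\omega^{-\frac12})$ by Proposition \ref{prop.NC}.
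The middle factor is $\OO(\hbar/t(y))$ from $H^1_\hbar$ to $L^2$. By \eqref{eq.J} and the
energy identity, $(P_0-i\omega)^{-1}v_y$ is $\OO(\omega^{-\frac12})$ from $L^2$ to
$H^1_\hbar$.
\end{proof}

\subsection{Frequencies of order $\hbar$}

In this subsection, $\hbar\to0$ and $r=\hbar/\omega$ tends to a small positive limit. We
first observe that a kernel with profile $\psi\otimes\varphi_0$ acts as the multiplication
by $\psi$.

\begin{lemma}\label{lem.replace}
If $\phi\in\cK_s$ and $\phi^\sharp\to\psi\otimes\varphi_0$ with $\psi\in L^2(\Omega)$, then
$\tn{G(\Delta-\psi)}=\tn{(\Delta-\psi)\bar G}\to0$.
\end{lemma}

\begin{proof}
The function $w=v\varphi_0$ is radial and $\int wj=1$. Let
$q=\frac{\cos|\cdot|}{4\pi|\cdot|}*(w-\delta_0)$, so that $(-\nabla^2-1)q=w-\delta_0$. By
the mean value property for the Helmholtz equation, $q=0$ for $|z|>R_0$, and thus
$q\in L^2$. If $t(y)>2R_0\hbar$ and $u=Gf$, then
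\[
\Big|\int w(z)u(y+\hbar z)\,\dd z-u(y)\Big|
\leq C\hbar^{-\frac32}\|(\hbar^2\nabla^2+1)u\|\leq C\hbar^{-\frac32}\omega\|f\| .
\]
If the profile is exactly $\psi\otimes\varphi_0$, these points $y$ therefore contribute
$\OO(\omega)\|\psi\|^2$ to $\tn{G(\Delta-\psi)}^2$. The other points, and the difference
$\phi^\sharp-\psi\otimes\varphi_0$, contribute $o(1)$ by \eqref{eq.Abound} and
\eqref{eq.point}.
\end{proof}

We also need a local Weyl law. It follows from the propagation of singularities, and we
prove it in Appendix \ref{sec.app}. We equip $\Omega\times\mathbb S^2$ with the product of
the Lebesgue measure and the uniform probability.

\begin{proposition}\label{prop.Weyl}
Let $l\in\{1,2\}$. Let $Q_1,Q_2$ be fixed differential operators with coefficients in
$C_c^\infty(\Omega)$, of orders $m_1,m_2\leq2l-2$ and with principal symbols $q_1,q_2$.
Then
\[
\Big|\tr\big[(\hbar^{m_1}Q_1G^l)^*\,\hbar^{m_2}Q_2G^l\big]
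-\frac{\langle q_1,q_2\rangle}{4\pi l}\Big|\leq Cr^3\|q_1\|\|q_2\|+o(1),
\]
with the scalar product and norm of $L^2(\Omega\times\mathbb S^2)$. The constant $C$ does
not depend on $Q_1,Q_2$.
\end{proposition}

By density and \eqref{eq.mult}, we obtain, for all $\psi$ and $F$ in $L^2(\Omega)$,
\begin{equation}\label{eq.Weyl}
\begin{split}
\tn{\psi G^l}^2&=\frac{1+\OO(r^3)}{4\pi l}\|\psi\|^2+o(1),\\
\tn{F\cdot\hbar\nabla G^2}^2&=\frac{1+\OO(r^3)}{24\pi}\|F\|^2+o(1).
\end{split}
\end{equation}

\section{An averaging effect near the boundary}\label{sec.4}

Let $d(x,y)=\min(t(x),t(y))$, which we also view as a function of $(y,z)$. The one-body
form $\sA$ has neither of the following two properties of $\sB$.

\begin{proposition}\label{prop.avg}
Let $\phi\in\cK$ and $\hbar\leq\omega\leq1$.
\begin{enumerate}[\rm(i)]
\item If $\sigma\in(0,1]$ and $\phi$ is supported in $\{d\leq\sigma r\}$, then
$\sB(\phi)\leq C(\sigma+\omega)^{\frac1{14}}\|\phi^\sharp\|^2$.
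\item If $\hbar\to0$, $r$ has a positive limit and $\phi^\sharp\rightharpoonup0$ weakly,
then $\sB(\phi)\to0$.
\end{enumerate}
\end{proposition}

\subsection{Regularity near the diagonal}

Proposition \ref{prop.avg} is dual to a quantum counterpart of the velocity averaging lemma
of kinetic theory \cite{GLPS}. Let $\mathcal A_\omega$ be the set of kernels
\[
\alpha(x,y)=\sum_{|E_j|,|E_k|\leq\omega}\alpha_{jk}u_j(x)u_k(y)\qquad\text{with}\quad
\|\alpha\|_2^2\leq\omega^{-1}.
\]
In a chart, we extend $\alpha$ in each variable as in Section \ref{sec.3}, and we let
$u(y,z)=\hbar^{\frac32}\alpha(y+\hbar z,y)$.

\begin{lemma}\label{lem.core}
Fix a compact subset $\mathcal C$ of a chart and a ball $\mathcal B\subset\R^3$ centered at
$0$. There is $C$ such that the following holds for $\hbar\leq\omega\leq1$,
$C\leq R\leq\omega^{-\frac12}$ and $\alpha\in\mathcal A_\omega$. We have $u=u'+u''$ on
$\mathcal C\times\mathcal B$, where $u'\in H^1(\R^3\times\mathcal B)$ and
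\[
\|u'\|+\|\nabla_zu'\|\leq C,\qquad\|\nabla_yu'\|\leq\frac{CR^2}r,\qquad
\|u''\|^2\leq\frac{C\ln R}R .
\]
\end{lemma}

\begin{proof}
\emph{Two equations.} Let $\partial=\nabla_z$ and $\partial'=\nabla_z-\hbar\nabla_y$. On
$u$, these operators correspond to $\hbar\nabla_x$ and $-\hbar\nabla_y$ on $\alpha$. For
the moment, all norms are taken in $L^2(\mathcal C'\times\{|z|\leq2R\})$, where
$\mathcal C'$ is a fixed compact neighborhood of $\mathcal C$. Note that
$R\hbar\leq R^{-1}$.

The kernels $\alpha$, $\omega^{-1}P_x\alpha$ and $\omega^{-1}P_y\alpha$ belong to
$\mathcal A_\omega$. We apply Proposition \ref{prop.NC} to them in one variable, with a
ball centered at the other one. This shows that $u$, $\partial u$,
$\partial_i\partial_ju$ and $\partial'u$ are $\OO(R^{\frac12})$. Using \eqref{eq.chart}
and $|a(y+\hbar z)-a(y)|\leq CR\hbar$, we also get
\begin{equation}\label{eq.two}
\|(a^{ij}(y)\partial_i\partial_j+1)u\|+\|(a^{ij}(y)\partial'_i\partial'_j+1)u\|
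\leq CR^{\frac32}\omega .
\end{equation}
We subtract these two equations. Since $\partial-\partial'=\hbar\nabla_y$ and $a$ is
Lipschitz, we obtain a transport equation:
\begin{equation}\label{eq.transport}
\big\|\nabla_y\cdot\big(a(y)(\partial+\partial')u\big)\big\|\leq CR^{\frac32}r^{-1}.
\end{equation}

\emph{Freezing the metric.} Take cutoffs $\chi_p(y)$ with bounded overlap, supported in
balls $B(y_p,R^{-1})\subset\mathcal C'$, such that $|\nabla\chi_p|\leq CR$ and
$\sum_p\chi_p^2=1$ on $\mathcal C$. Let $u_p=\chi_pu$ and $a_p=a(y_p)$. From
\eqref{eq.two}, \eqref{eq.transport} and $R^2\omega\leq1$, we get
\[
(a_p^{ij}\partial_i\partial_j+1)u_p=f_p,\qquad
\nabla_y\cdot\big(a_p(\partial+\partial')u_p\big)=\nabla_y\cdot F_p+h_p,
\]
where $F_p=(a_p-a)\chi_p(\partial+\partial')u-\hbar(a_p\nabla\chi_p)u$ and
\[
\sum_p\big(\|f_p\|^2+\|F_p\|^2\big)\leq\frac CR,\qquad
\sum_p\|h_p\|^2\leq\frac{CR^3}{r^2}.
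\]

\emph{High frequencies.} Let $\chi$ be a cutoff equal to $1$ on $\{|z|\leq1\}$ and
supported in $\{|z|<2\}$. Let $\hat u_p(k,\xi)$ be the Fourier transform of
$\chi(z/R)u_p$ in $(y,z)$, and let
\[
m_p(k,\xi)=\frac1R+|\xi\cdot a_p\xi-1|+\Big|\frac k{|k|}\cdot a_p(2\xi-\hbar k)\Big| .
\]
For $|k|\geq k_0:=R^2/r$, we divide the second equation by $|k|$. The commutators with
$\chi(z/R)$ are then $\OO(R^{-1})$ times $u_p$ or $\partial u_p$. Hence
\[
\sum_p\iint_{|k|\geq k_0}m_p^2|\hat u_p|^2\,\dd k\,\dd\xi\leq\frac CR .
\]
On the other hand, $\int m_p^{-2}\dd\xi\leq C\ln R$ uniformly in $p$ and $k$. Indeed, after
a linear change of variables we have
$Cm_p\geq R^{-1}+||\xi|^2-1|+|\xi_1-\xi_*|$ for some $\xi_*\in\R$. The region $|\xi|\geq2$
contributes $\OO(1)$. In the region $|\xi|\leq2$, we let $s=|\xi|^2-1$, and the measure
becomes $\pi\,\dd s\,\dd\xi_1$ after integration in the angle.

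Write $u_p=u_p'+u_p''$, where $u_p''$ carries the frequencies $|k|\geq k_0$. By Fourier
inversion in $\xi$ and the Cauchy--Schwarz inequality,
\[
\sum_p\sup_{|z|\leq R}\|u_p''(\cdot,z)\|_{L^2(\R^3)}^2\leq\frac{C\ln R}R .
\]
We let $u'=\sum_p\chi_pu_p'$ and $u''=\sum_p\chi_pu_p''$. The bounds on $u'$ follow from
$|k|\leq k_0$ and $R\leq k_0$, since $u$ and $\partial u$ are $\OO(1)$ in
$L^2(\mathcal C'\times\mathcal B)$ by Proposition \ref{prop.NC}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.avg}]
Let $1\leq L\leq\omega^{-1}$. For $|E|\geq L\omega$, we have
$(1+E^2/\omega^2)^{-1}\leq2L^{-2}(1+E^2/(L\omega)^2)^{-1}$. Hence \eqref{eq.Abound}, at the
frequency $L\omega$, gives
$\tn{\mathbf 1(|P|>L\omega)G\Delta}^2\leq CL^{-1}\|\phi^\sharp\|^2$. The same holds in the
second variable. Arguing as for \eqref{eq.CS}, we find
\begin{equation}\label{eq.dual}
\sB(\phi)\leq CL^{-\frac12}\|\phi^\sharp\|^2
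+L\sup_{\alpha\in\mathcal A_{L\omega}}\hbar^3|\langle\alpha,\Delta\rangle|^2 .
\end{equation}

(i) We may assume that $\sigma+\omega$ is small. On the support of $\phi$, we have
$t(y)\leq(\sigma+R_0\omega)r$. We cover this region by finitely many reflected charts. We
then apply Lemma \ref{lem.core} with $R=(\sigma+\omega)^{-\frac13}$, together with
$\int_{|t|\leq s}|u'|^2\leq4s\|u'\|\|\nabla_yu'\|$. For $\alpha\in\mathcal A_\omega$, this
gives
\[
\iint_{\operatorname{supp}\phi}|\alpha|^2\leq C\Big(R^2(\sigma+\omega)+\frac{\ln R}R\Big)
\leq C(\sigma+\omega)^{\frac14}.
\]
We use this bound with $(L\sigma,L\omega)$ in place of $(\sigma,\omega)$. Then
\eqref{eq.dual} becomes
$\sB(\phi)\leq C\big(L^{-\frac12}+L^{\frac54}(\sigma+\omega)^{\frac14}\big)\|\phi^\sharp\|^2$,
and we choose $L=(\sigma+\omega)^{-\frac17}$.

(ii) Since $\sB^{\frac12}$ is a seminorm, (i) allows us to assume that $\phi^\sharp$
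vanishes for $y$ outside a fixed compact subset of $\Omega$. In the Euclidean chart,
$\hbar^{\frac32}\langle\alpha,\Delta\rangle=\langle u,v\phi^\sharp\rangle$. For fixed $L$
and $R$, the functions $u'$ are bounded in $H^1$. By Rellich's theorem,
$\langle u',v\phi^\sharp\rangle\to0$ uniformly in $\alpha$. Thus
$\limsup\sB(\phi)\leq C(L^{-\frac12}+LR^{-1}\ln R)$. We let $R\to+\infty$ and then
$L\to+\infty$.
\end{proof}

\subsection{Summation over the scales}

The sum in the next statement runs over about $|\ln\hbar|$ dyadic scales, and yet the bound
is uniform in $\hbar$.

\begin{proposition}\label{prop.sum}
Assume that $\omega_0\geq\hbar$. For $\phi\in\cK_s$, $N\geq0$ and $s\in(0,1]$,
\[
\sum_{n\geq N,\ \omega_n\leq s}c_n\big(\sB_n(\phi)-\mathfrak e\|\phi^\sharp\|^2\big)
\leq Cs^{\frac1{14}}\|\phi^\sharp\|^2
+C_s\iint\min\Big(1,\frac{r_N}d\Big)|\phi^\sharp|^2,
\]
where $C_s$ does not depend on $N$, $T$ or $\hbar$.
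\end{proposition}

\begin{proof}
Let $\sigma_n=s(r_n/r_N)^\theta$, with $\theta>0$ to be chosen, and let
$\eta_n=(\sigma_n+\omega_n)^{\frac1{14}}$. For each $n$, we split $\phi=\phi_1+\phi_2$ with
$\phi_1=\mathbf 1(d\leq\sigma_nr_n)\phi$. Both pieces are symmetric. Proposition
\ref{prop.avg}(i), Lemma \ref{lem.WBA} and \eqref{eq.Abound} give
\[
\sB_n(\phi)\leq\sA_n(\phi_2)+C\eta_n^{\frac12}\|\phi_1^\sharp\|\|\phi^\sharp\|
\leq\sA_n(\phi_2)+\frac{\mathfrak e}2\|\phi_1^\sharp\|^2+C\eta_n\|\phi^\sharp\|^2 .
\]
By Lemma \ref{lem.bulk} and \eqref{eq.J}, it follows that
\[
\sB_n(\phi)-\mathfrak e\|\phi^\sharp\|^2\leq\iint\big(C\eta_n+w_n(d)\big)|\phi^\sharp|^2,
\qquad
w_n(d)=\begin{cases}-\mathfrak e/2&\text{if }d\leq\sigma_nr_n,\\
C\min(1,r_n/d)&\text{otherwise.}\end{cases}
\]

Fix $d$, and let $n_1\geq N$ be the first index such that $d>\sigma_{n_1}r_{n_1}$. If
$\omega_{n_1}>s$, all the $w_n(d)$ in the sum are negative. Otherwise, we have
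\[
\sum_{N\leq n<n_1}c_n\geq\frac2\pi\ln\frac{r_N}{r_{n_1}},
\]
whereas
\[
\sum_{n\geq n_1}c_n\min\Big(1,\frac{r_n}d\Big)\leq C\Big(1+\ln\frac1{\sigma_{n_1}}\Big)
=C\Big(1+\ln\frac1s+\theta\ln\frac{r_N}{r_{n_1}}\Big).
\]
None of the constants so far depends on $\theta$. We fix $\theta$ so small that the
negative terms absorb the last logarithm. Then $\sum c_nw_n(d)\leq C_s$. We also have
$\sum c_nw_n(d)\leq C\sum_{n\geq N}c_nr_n/d\leq Cr_N/d$. Finally,
$\sum c_n\eta_n\leq Cs^{\frac1{14}}$ over our range of indices.
\end{proof}

\section{The two limits and their consequences}\label{sec.5}

We say that a sequence of parameters $(\hbar,T,g)$ is \emph{of type} $(\ell,\tau)$ if
\[
\hbar\to0,\qquad\hbar/T\to\ell,\qquad\ln(T_c/T)\to\tau .
\]
The number $\ell>0$ is always assumed small enough for the results of Section \ref{sec.3}
to apply. Along such a sequence, $r_n$ tends to $\ell/((2n+1)\pi)$, and we keep the
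notation $r_n$ for this limit. We record that
\begin{equation}\label{eq.zeta}
\sum_{n\geq0}c_nr_n^2=\frac{7\zeta(3)}{2\pi^3}\ell^2=\frac{6\varkappa}\pi\ell^2 .
\end{equation}

\subsection{The limit $\hbar\to0$}

\begin{proposition}\label{prop.first}
Along a sequence of type $(\ell,\tau)$, let $\phi\in\cK_s$ satisfy
$\|\phi^\sharp\|=\|\varphi_0\|$ and
\begin{equation}\label{eq.hypB}
g^{-1}\|\phi^\sharp\|^2\le\sum_nc_n\sB_n(\phi).
\end{equation}
Then, along a subsequence, $\phi^\sharp\to\psi\otimes\varphi_0$ in $L^2$ for some $\psi$
with $\|\psi\|=1$. Moreover, for every $N\geq0$,
\begin{equation}\label{eq.first}
\liminf_{\hbar\to0}\Big(g^{-1}\|\phi^\sharp\|^2-\sum_{n<N}c_n\sA_n(\phi)
-\sum_{n\geq N}c_n\sB_n(\phi)\Big)\geq-\frac\tau{2\pi^2}-C\ell^3 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Compactness.} Recall that $\mathfrak e\|\varphi_0\|^2=\frac1{4\pi}$. We use
Proposition \ref{prop.sum} with $s=1$, and \eqref{eq.Abound} for $\omega_n>1$. Together
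with \eqref{eq.J}, this gives $\sum_{n\geq N}c_n(\sB_n(\phi)-e_n)\leq C$. Hence, by
\eqref{eq.hypB} and \eqref{eq.g},
\[
\sum_{n<N}c_n\Big(\frac1{4\pi}-\limsup_{\hbar\to0}\sB_n(\phi)\Big)\leq C+|\tau|
\qquad\text{for all }N .
\]
This is also true along any subsequence. Since $\sum c_n$ diverges,
\begin{equation}\label{eq.limsupB}
\limsup_{n\to+\infty}\limsup_{\hbar\to0}\sB_n(\phi)\geq\frac1{4\pi}.
\end{equation}
We may assume that $\phi^\sharp\rightharpoonup\Psi$. Let $\phi'\in\cK$ be the kernel with
profile $\mathbf 1(y+\hbar z\in\Omega)\Psi$. By Proposition \ref{prop.avg}(ii),
$\sB_n(\phi-\phi')\to0$. We apply \eqref{eq.CS} to $\phi'$, and Lemma \ref{lem.bulk} to
$\phi'$ and to its transpose. With $\epsilon_n=C\iint\min(1,r_n/t(y))|\Psi|^2$, we get
\[
\limsup_{\hbar\to0}\sB_n(\phi)^2\leq\big(\langle\Psi,J_0\Psi\rangle+\epsilon_n\big)
\big(\mathfrak e\|\Psi\|^2+\epsilon_n\big).
\]
Now $\epsilon_n\to0$ and
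$\langle\Psi,J_0\Psi\rangle\leq\mathfrak e\|\Psi\|^2\leq\frac1{4\pi}$. By
\eqref{eq.limsupB}, both inequalities are equalities. The second one shows that the
convergence is strong. The first one, with Assumption \ref{hyp.V}, shows that
$\Psi=\psi\otimes\varphi_0$.

\emph{Lower bound.} Since $\sB_n\leq\sA_n$, it is enough to consider $N$ as large as we
wish. In view of \eqref{eq.g}, we compare each term with $e_n$.

For $n<N$, Lemma \ref{lem.replace} and \eqref{eq.Weyl} give
$\sA_n(\phi)=e_n+\OO(r_n^3)+o(1)$. These terms contribute $\OO(\ell^3)$, uniformly in $N$.

For $n\geq N$ and $\omega_n\leq s$, Proposition \ref{prop.sum} and \eqref{eq.J} give
\[
\limsup_{\hbar\to0}\sum c_n(\sB_n(\phi)-e_n)\leq Cs^{\frac1{14}}
+C_s\int_\Omega\min\Big(1,\frac{r_N}t\Big)|\psi|^2 .
\]

For $\omega_n>s$, Lemma \ref{lem.bulk} and the strong convergence give
$\sB_n(\phi)\leq\sA_n(\phi)\leq e_n+o(1)\omega_n^{-1}$, uniformly in $n$. As
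$\sum_{\omega_n>s}c_n\omega_n^{-1}\leq C/s$, these terms contribute $o(1)$.

We conclude by letting $N\to+\infty$ and then $s\to0$.
\end{proof}

\subsection{The limit $\ell\to0$}

\begin{proposition}\label{prop.second}
Consider, for each $k$, a sequence of type $(\ell_k,\tau_k)$, where $\ell_k\to0$ and
$\tau_k/(\varkappa\ell_k^2)\to\Lambda\in\R$. Along these sequences, let $\mu>0$ and
$\phi\in\cK_s$ satisfy $\|\phi^\sharp\|=\|\varphi_0\|$ and $\cG(\hbar\mu\phi)\leq0$. After
extraction of subsequences, there are $\mu_\infty\in[0,+\infty)$ and $\psi\in H^1(\Omega)$
such that $\|\psi\|=1$,
\[
\lim_k\lim_\hbar\mu=\mu_\infty,\qquad\lim_k\lim_\hbar\phi^\sharp=\psi\otimes\varphi_0
\quad\text{in }L^2,
\]
and
\[
\liminf_k\liminf_\hbar\frac{2\pi^2}{\varkappa\ell_k^2}
\frac{\cG(\hbar\mu\phi)}{(\hbar\mu)^2}
\geq\int_\Omega\Big(|\bD\psi|^2+\frac34\mu_\infty^2|\psi|^4\Big)-\Lambda .
\]
\end{proposition}

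\begin{proof}
We first fix a large $k$. By Lemma \ref{lem.WBA}, \eqref{eq.hypB} holds, so we may assume
that $\phi^\sharp\to\psi_k\otimes\varphi_0$. We use Lemma \ref{lem.UV} for $n<N$ and
$\sW_n\leq\sB_n$ for $n\geq N$. Then \eqref{eq.first} gives
\begin{equation}\label{eq.budget}
0\geq\frac{\cG(\hbar\mu\phi)}{(\hbar\mu)^2}\geq\sum_{n<N}c_nr_n^2(\sU_n+\sV_n)
-\frac{\tau_k}{2\pi^2}-C\ell_k^3+o(1).
\end{equation}
In particular $\sU_n+\sV_n\leq C_n$ for small $\hbar$, uniformly in $k$. We now fix $n$ and
drop it from the notation. Constants may depend on $n$ but not on $k$, and $o(1)$ refers to
$\hbar\to0$.

\emph{Step 1: the amplitude and the quartic term.} The Legendre transform of $\Phi$ is
$\Phi^*(s)=-s-\ln(1-s)$, and $\Phi^*(s)\leq\frac12s^2(1+2s)$ on $[0,\frac12]$. For a
Hilbert--Schmidt operator $0\leq X\leq\frac12$, Young's inequality in the eigenbases of $X$
and $Y$ gives $\tr\Phi(Y)\geq\tr XY-\tr\Phi^*(X)$. We take $X=\beta G\chi^2G$, with
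$\chi\in C^\infty(\overline\Omega,\R)$ and $0<\beta\|\chi\|_\infty^2\leq\frac12$. This
yields
\begin{equation}\label{eq.young}
\tr\Phi(Y)\geq\beta\mu^2r^2\tn{\chi G^2\Delta}^2
-\frac{\beta^2}2\big(1+2\beta\|\chi\|_\infty^2\big)\tn{\chi^2G^2}^2 .
\end{equation}
Writing $G^2$ as a difference of resolvents, we see that
$\|[\chi,G^2]G^{-1}\|_{\op}\leq C_\chi r$. Lemma \ref{lem.replace} and \eqref{eq.Weyl} then
give
\[
\tn{\chi G^2\Delta}^2=\frac1{8\pi}\int\chi^2|\psi_k|^2+\OO(r)+o(1),\qquad
\tn{\chi^2G^2}^2=\frac1{8\pi}\int\chi^4+\OO(r)+o(1).
\]
Choose first $\chi=1$ and $\beta=c\min(\mu^2r^2,1)$ with $c$ small. We get
$\sU\geq c'\min(\mu^2,r^{-2})$. Since $\sU\leq C$ and $r$ is small, $\mu$ is bounded,
uniformly in $k$. We extract subsequences so that $\mu$, and all the $\sU_n$ and $\sV_n$,
converge as $\hbar\to0$ and then as $k\to+\infty$. We can now choose $\beta=\mu^2r^2$ in
\eqref{eq.young}, which gives
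\begin{equation}\label{eq.U}
\sU\geq\frac{\mu^2}{8\pi}\int\Big(\chi^2|\psi_k|^2-\frac12\chi^4\Big)-C_\chi r+o(1).
\end{equation}

\emph{Step 2: the gradient term.} For $F\in C_c^\infty(\Omega,\C^3)$, let
$L=-i\hbar F\cdot\nabla$ and $Q=\hbar^{-1}(PL-L\bar P)$. The operator $\hbar^{-2}Q$ does
not depend on $\hbar$. It has order two, with principal symbol
$2\sum_{i,j}(D_iF_j)\xi_i\xi_j$, where $\bD=(D_1,D_2,D_3)$. The mean of this symbol over
$\mathbb S^2$ is $\frac23\bD\cdot F$.

We test $K$ against $X=G^{-1}L\bar G^3$. By Lemma \ref{lem.replace} and Proposition
\ref{prop.Weyl}, extended to $\psi_k\in L^2$ by density,
\begin{equation}\label{eq.pairing}
\tr X^*K=\tr\big[(Q\bar G^2)^*\Delta\bar G^2\big]
=\frac1{12\pi}\langle\bD\cdot F,\psi_k\rangle+\OO(r^3\|F\|_{H^1})+o(1).
\end{equation}
Up to a unitary factor on the left, $X$ is equal to
\[
(P/\omega+i)L\bar G^3=L(\bar P/\omega+i)\bar G^3+rQ\bar G^3 .
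\]
Hence $\|X\|_{\op}\leq C_F$ and, by Proposition \ref{prop.Weyl},
\begin{equation}\label{eq.X}
\tn X\leq(24\pi)^{-\frac12}\|F\|+Cr\|F\|_{H^1}+o(1).
\end{equation}
Since $\tn K\leq C$ by \eqref{eq.K}, we obtain a first estimate,
\begin{equation}\label{eq.rough}
|\langle\bD\cdot F,\psi_k\rangle|\leq C\big(\|F\|+\ell_k\|F\|_{H^1}\big).
\end{equation}

To get the sharp constant, let $\Pi=\mathbf 1(Y>r)$. We have
$\tr\Pi\leq r^{-1}\tr Y\leq Cr$, and thus $\tn{\Pi X}+\tn{X\bar\Pi}\leq C_Fr^{\frac12}$.
Moreover $\tn{(1-\Pi)K(1-\bar\Pi)}\leq(1+r)\tn{\tilde K}$. Therefore
\[
|\tr X^*K|\leq(1+r)\tn X\sqrt{2\sV}+C_Fr^{\frac12}.
\]
With \eqref{eq.pairing} and \eqref{eq.X}, this gives
\begin{equation}\label{eq.sharp}
|\langle\bD\cdot F,\psi_k\rangle|\leq\sqrt{12\pi\sV}\,\|F\|+C_F\ell_k^{\frac12}+o(1).
\end{equation}

\emph{Step 3: conclusion.} We may assume that $\psi_k\rightharpoonup\psi$ in $L^2(\Omega)$.
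By \eqref{eq.sharp}, $\psi\in H^1(\Omega)$ and
$\lim_k\lim_\hbar\sV\geq\frac1{12\pi}\|\bD\psi\|^2$.

By density, \eqref{eq.rough} holds for all $F\in H^1_0(\Omega,\C^3)$. Since
$H^1_0\subset L^2$ is compact, it implies that $\nabla(\psi_k-\psi)\to0$ in
$H^{-1}(\Omega)$. We now use the inequality of Ne\v cas \cite{Ne},
\[
\|f\|_{L^2(\Omega)}\leq C\big(\|f\|_{H^{-1}(\Omega)}+\|\nabla f\|_{H^{-1}(\Omega)}\big).
\]
It shows that $\psi_k\to\psi$ strongly. In particular no mass is lost at the boundary, and
$\|\psi\|=1$.

We pass to the limit in \eqref{eq.U} and let $\chi$ tend to $|\psi|$ in $L^4$. This gives
$\lim_k\lim_\hbar\sU\geq\frac1{16\pi}\mu_\infty^2\int|\psi|^4$. For every $n$, we have thus
proved that
\[
\lim_k\lim_\hbar(\sU_n+\sV_n)\geq\frac1{12\pi}\int_\Omega
\Big(|\bD\psi|^2+\frac34\mu_\infty^2|\psi|^4\Big).
\]
It remains to insert this in \eqref{eq.budget}, to let $N\to+\infty$, and to use
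\eqref{eq.zeta}.
\end{proof}

\subsection{Trial states}

Let $\psi\in C^\infty(\overline\Omega)$ with $\|\psi\|=1$. No boundary condition is
imposed. We define $\phi_\psi\in\cK_s$ by
\[
\phi_\psi(x,y)=\frac{\psi(x)+\psi(y)}2\,\hbar^{-3}\varphi_0\Big(\frac{x-y}\hbar\Big).
\]

\begin{proposition}\label{prop.trial}
Let $\mu_0>0$. There is $C$, depending on $\psi$ and $\mu_0$, such that along every
sequence of type $(\ell,\tau)$ with $\ell\leq C^{-1}$,
\[
\limsup_{\hbar\to0}\sup_{0<\mu\leq\mu_0}\frac{\cG(\hbar\mu\phi_\psi)}{(\hbar\mu)^2}
\leq\frac{\varkappa\ell^2}{2\pi^2}\int_\Omega\Big(|\bD\psi|^2+\frac34\mu_0^2|\psi|^4\Big)
-\frac\tau{2\pi^2}+C\ell^3 .
\]
\end{proposition}

\begin{proof}
We have $\|\phi_\psi^\sharp-\psi\otimes\varphi_0\|\leq C\hbar^{\frac12}$ and, by the Schur
test, $\|\Delta\|_{\op}\leq C$. In particular $\|\mu r^2\tilde K\|_{\op}\leq Cr$, so that
\[
\sU\leq\tfrac12\mu_0^2\tn{ZZ^*}^2,\qquad\sV\leq\tfrac12(1+Cr^2)\tn K^2 .
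\]
Since $g^{-1}=\OO(|\ln\hbar|)$, Lemma \ref{lem.UV} and \eqref{eq.g} show that
$(\hbar\mu)^{-2}\cG(\hbar\mu\phi_\psi)$ is at most
\begin{equation}\label{eq.upper}
\sum_nc_n\Big(e_n-\sA_n+\frac{r_n^2}2\big(\mu_0^2\tn{Z_nZ_n^*}^2
+(1+Cr_n^2)\tn{K_n}^2\big)\Big)-\frac\tau{2\pi^2}+o(1).
\end{equation}

\emph{Domination.} Let us show that the $n$-th term is $\OO(c_nr_n^{\frac12})$, uniformly
in $\hbar$. Lemma \ref{lem.bulk} and \eqref{eq.J} give $|e_n-\sA_n|\leq Cr_n^{\frac12}$, and
\eqref{eq.Abound} gives $\tn{ZZ^*}\leq C$. It remains to bound $r^2\tn K^2$.

Let $\rho=(\hbar/\min(1,\omega))^{\frac12}$, and let $\chi\in C_c^\infty(\Omega)$ be a
cutoff at the scale $\rho$, equal to $1$ on $\{t\geq\rho\}$. The kernel
$(1-\chi(x)\chi(y))\Delta$ has a profile of squared norm $\OO(\rho)$. By
\eqref{eq.Abound}, it contributes at most $C\rho\min(1,\omega^{-1})\leq Cr^{\frac12}$. For
$\Delta'=\chi(x)\chi(y)\Delta$, the kernel of $P\Delta'-\Delta'\bar P$ is
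$(P_x-P_y)\Delta'$. The second derivatives of $v\varphi_0$ cancel in this expression, whose
profile is therefore $\OO(\hbar/\rho)$. By \eqref{eq.Abound}, $\Delta'$ contributes at most
$Cr^2\rho^{-2}\leq Cr$.

\emph{Termwise limits.} Fix $n$. By Lemma \ref{lem.replace}, we may replace $\Delta$ by the
multiplication by $\psi$ in $Z$ and $K$. Then \eqref{eq.Weyl} gives
$e_n-\sA_n=\OO(r^3)+o(1)$ and
\[
\tn{ZZ^*}^2\leq\tn{\,|\psi|^2G^2}^2+o(1)=\frac1{8\pi}\int|\psi|^4+\OO(r^3)+o(1).
\]
The multiplication by $\psi$ preserves $\mathrm{Dom}(P)$, whatever the boundary values of
$\psi$. Hence $P\psi-\psi\bar P=2\hbar L+\hbar^2f$ with no boundary term, where
$L=-i\hbar(\bD\psi)\cdot\nabla$ and $f$ is a smooth function. As in \eqref{eq.CS}, we have
$\tn{GL\bar G}^2\leq\tn{L\bar G^2}\tn{L^*G^2}$, where $L^*$ is the formal adjoint.
Therefore \eqref{eq.Weyl} gives
\[
\tn K^2\leq\frac1{6\pi}\|\bD\psi\|^2+\OO(r^3)+o(1).
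\]
We conclude by applying Fatou's lemma to \eqref{eq.upper} and using \eqref{eq.zeta}.
\end{proof}

\subsection{Proof of Theorems \ref{thm.Tc} and \ref{thm.GL}}

Suppose that a statement does not hold in the weak coupling regime. Then it fails for some
$\eps_k\to0$ and, for each $k$, along a sequence $\hbar\to0$. If $\ln(T_c/T)$ is bounded
along this sequence, we may assume that the sequence is of type
$(\eps_ke^{\tau_k},\tau_k)$. We use this remark throughout.

\subsubsection*{Theorem \ref{thm.Tc}(i) and (iii)}
Let $\varrho\neq\varrho_0$ satisfy $\cF(\varrho)\leq F_0$. Then $\phi_\varrho\neq0$, since
otherwise $\cF(\varrho)=\cF_0(\varrho)>F_0$. We write $\phi_\varrho=\hbar\mu\phi$ with
$\|\phi^\sharp\|=\|\varphi_0\|$. Proposition \ref{prop.gap} gives
$\cG(\hbar\mu\phi)\leq0$.

In the weak coupling regime, we must have $T<T_ce^{\eps^2}$. Otherwise, by Lemma
\ref{lem.WBA}, \eqref{eq.hypB} would hold at the temperature $T_ce^{\eps^2}$. Then
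\eqref{eq.first} with $N=0$ and $\tau=-\eps_k^2$ would give
$0\geq\eps_k^2/(2\pi^2)-C\eps_k^3$, which is absurd.

Assume now that $T\geq T_{\Lambda_k}$ with $\Lambda_k\to\Lambda_*$. After extraction,
Proposition \ref{prop.second} applies with some $\Lambda\leq\Lambda_*$. It provides a
normalized $\psi\in H^1(\Omega)$ with $\|\bD\psi\|^2\leq\Lambda_*$. For
$\Lambda_k=\lambda-\delta$ this is impossible, which proves (i). If (iii) failed for every
$\eta$, we could take $\Lambda_k=\lambda+1/k$. Then $\psi$ would be a ground state, and the
convergence of $\phi^\sharp$ to $\psi\otimes\varphi_0$ would be a contradiction.

\subsubsection*{Theorem \ref{thm.Tc}(ii)}
Let $\psi$ be a normalized ground state, which is smooth up to the boundary. Summing over
$n$, we find
\begin{gather*}
\mathcal Q_T:=\lim_{\mu\to0}\frac{\cG(\hbar\mu\phi_\psi)}{(\hbar\mu)^2}
=g^{-1}\|\phi_\psi^\sharp\|^2-\hbar^3\sum_{j,k}\mathfrak l_T(E_j,E_k)|\Delta_{jk}|^2,\\
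\mathfrak l_T(E,E')=\frac{\tanh(E/2T)+\tanh(E'/2T)}{E+E'}\geq0 .
\end{gather*}
It is enough to show that $\mathcal Q_T<0$. Fix $\tau_*>0$. Along a sequence of type
$(\eps e^\tau,\tau)$ with $\tau\leq\tau_*$ and $\eps$ small, Proposition \ref{prop.trial}
gives
\begin{equation}\label{eq.QT}
2\pi^2\limsup\mathcal Q_T\leq\varkappa\eps^2e^{2\tau}\lambda-\tau+C_{\tau_*}\eps^3 .
\end{equation}
For small $\eps$, the right-hand side is negative on the whole interval
$\varkappa\eps^2(\lambda+\delta)\leq\tau\leq\tau_*$. This proves (ii) for
$T\geq T':=T_ce^{-\tau_*}$.

Now let $T\leq T'$. If $EE'\geq0$, then $\mathfrak l_T\geq\mathfrak l_{T'}$. If $EE'<0$,
the mean value theorem gives
\[
\mathfrak l_{T'}(E,E')\leq\frac1{2T'}\cosh^{-2}\Big(\frac{\min(|E|,|E'|)}{2T'}\Big)
\leq\frac{CT'}{T'^2+E^2}+\frac{CT'}{T'^2+E'^2}.
\]
By \eqref{eq.Abound} with $\omega=T'\geq\hbar$, it follows that
$\mathcal Q_T\leq\mathcal Q_{T'}+C'$, where $C'$ does not depend on $\tau_*$. If we choose
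$\tau_*>2\pi^2C'$, then \eqref{eq.QT} shows that $\mathcal Q_T<0$.

\subsubsection*{Theorem \ref{thm.GL}}
For $T=T_\Lambda$, we have $\ell_k/\eps_k\to1$ and $\tau_k/(\varkappa\ell_k^2)\to\Lambda$.
Propositions \ref{prop.gap} and \ref{prop.trial}, with the density of
$C^\infty(\overline\Omega)$ in $H^1(\Omega)$, give
\[
\limsup_k\limsup_\hbar\frac{8\pi^2\hbar}{\varkappa\eps_k^2}(\inf\cF-F_0)
\leq\min\cE_\Lambda\leq0 .
\]
Conversely, for states with $\cF(\varrho)<F_0$, Propositions \ref{prop.gap} and
\ref{prop.second} give, after extraction,
\[
\liminf_k\liminf_\hbar\frac{8\pi^2\hbar}{\varkappa\eps_k^2}(\cF(\varrho)-F_0)
\geq\cE_\Lambda(\mu_\infty\psi),\qquad
\lim_k\lim_\hbar\hbar^{-1}\phi_\varrho^\sharp=\mu_\infty\psi\otimes\varphi_0 .
\]
This proves the first assertion. If $\Lambda>\lambda(\bA)$, then $\min\cE_\Lambda<0$. For
large $k$, states with $\cF(\varrho)\leq\inf\cF+\eps_k^2/(k\hbar)$ thus satisfy
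$\cF(\varrho)<F_0$, and the two displays show that $\mu_\infty\psi$ is a minimizer of
$\cE_\Lambda$. This proves the second assertion. \qed

\appendix

\section{Proof of Proposition \ref{prop.Weyl}}\label{sec.app}

The operator $H=\hbar^{-2}(P+1)$ does not depend on $\hbar$. Let $k_j^2$ be its
eigenvalues, with $k_j>0$, and let $w_j=\langle Q_1u_j,Q_2u_j\rangle$ and $m=m_1+m_2$. We
use two classical facts about the kernel $\mathcal W(s,x,y)$ of $\cos(s\sqrt H)$.

\begin{enumerate}[(a)]
\item Suppose that $x,y\in\Omega$ and that $(s,x,y;\sigma,\xi,-\xi')$ is in the wave front
set of $\mathcal W$. Then $|\sigma|=|\xi|=|\xi'|$, and $(x,\xi)$ and $(y,\xi')$ are joined
by a generalized billiard trajectory of length $|s|$. See \cite{AM,MS} and
\cite[Sections 24.5 and 29.3]{Ho}.
\item Let $\chi\in\mathscr S(\R)$, with $\hat\chi=1$ near $0$ and $\hat\chi$ supported close
enough to $0$, depending on $Q_1,Q_2$. Then, as $k\to+\infty$,
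\begin{equation}\label{eq.DG}
\sum_j\chi(k-k_j)w_j=\frac{\langle q_1,q_2\rangle}{2\pi^2}k^{2+m}+\OO(k^{1+m}).
\end{equation}
By finite propagation speed, this is the usual statement on a closed manifold, see
\cite{DG} and \cite[Section 29.1]{Ho}.
\end{enumerate}

There is $s_0>0$, depending only on $\Omega$, such that no periodic generalized trajectory
has length in $(0,s_0]$. Indeed, a short periodic trajectory meets the boundary, so it lies
in a normal chart. The tangential variables satisfy $\dot x'=a(x)\xi'$ and
$|\dot\xi'|\leq C|\xi'|^2$, including along gliding arcs. Hence
$x'(s)-x'(0)=s\,a(x(0))\xi'(0)+\OO(s^2|\xi'(0)|)$, and periodicity forces $\xi'(0)=0$. But
a normal ray is reflected once and then moves away from the boundary.

By (a), the distribution $\sum_jw_j\cos(sk_j)$ is therefore smooth for $0<|s|\leq s_0$. It
follows that \eqref{eq.DG} holds for one fixed $\chi$, independent of $Q_1,Q_2$, with
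$\hat\chi=1$ near $0$ and $\operatorname{supp}\hat\chi\subset(-s_0,s_0)$. As $k\to-\infty$,
the sum in \eqref{eq.DG} decays rapidly.

The quantity to be computed is $\hbar^{3+m}\omega^{-1}\sum_jf(k_j)w_j$, where
\[
f(k)=\Big(1+\frac{(\hbar^2k^2-1)^2}{\omega^2}\Big)^{-l}.
\]
The poles of $f$ are at distance at least $c/r$ from the real axis. Hence
$|f'''|\leq Cr^3f$ and $f(k+k')\leq(1+Cr|k'|)^{4l}f(k)$. Let $\check\chi(k)=\chi(-k)$. Its
integral is $1$ and its moments of order one and two vanish, so Taylor's formula gives
\begin{equation}\label{eq.conv}
|f*\check\chi-f|\leq Cr^3f .
\end{equation}
We integrate \eqref{eq.DG} against $f$ and change variables to
$E=(\hbar^2k^2-1)/\omega$. Since $m\leq4l-4$, dominated convergence applies, and
\[
\frac{\hbar^{3+m}}\omega\sum_j(f*\check\chi)(k_j)w_j\longrightarrow
\frac{\langle q_1,q_2\rangle}{4\pi^2}\int_\R\frac{\dd E}{(1+E^2)^l}
=\frac{\langle q_1,q_2\rangle}{4\pi l}.
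\]
When $Q_1=Q_2$, the $w_j$ are non-negative, and the result follows from \eqref{eq.conv} for
small $r$. The general case follows from this one, from \eqref{eq.conv}, and from the
Cauchy--Schwarz inequality. \qed

\end{document}
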